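\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\BAD}{\mathrm{BAD}}
\newcommand{\tN}{\mathrm{N}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\SL}{\mathrm{SL}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
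\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\title[Self-similar sets and nonlinear Cantor sets]{Sums and intersections of self-similar sets with nonlinear Cantor sets and non-recurrent sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $K\subseteq\R$ is a self-similar set, $F\subseteq\R$ is a nonlinear $C^3$ self-conformal set and $\dimH K+\dimH F>1$, then $K+F$ is the closure of its interior. This is the conclusion of Palis' conjecture for every such pair, with no genericity, thickness or separation assumption. The method also gives the exact dimension of intersections of non-recurrent sets with fractals when the avoided region is prescribed, so that Schmidt's game does not apply. For the Gauss map $T_G$, a closed set $E\ni0$ and a self-similar set $K\subseteq[0,1]$ with the open set condition, we obtain
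\[
\dimH\BAD(T_G,E)\cap K=\max\{0,\ \dimH\BAD(T_G,E)+\dimH K-1\},
\]
where $\BAD(T_G,E)$ consists of the points whose orbits do not accumulate on $E$. For example, the points of the middle-third Cantor set whose partial quotients are eventually $1$ or $2$ form a set of dimension $0.1622\ldots$. A similar formula is proved for twisted non-recurrent sets of the maps $x\mapsto qx\bmod 1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Diophantine approximation on fractals goes back to Mahler's question \cite{Mah} about rational approximation in the middle-third Cantor set $C$. One of its branches concerns badly approximable numbers and their dynamical analogues. Let $T_G$ be the Gauss map on $[0,1]$, with $T_G(0)=0$. For a closed set $E\subseteq[0,1]$ containing $0$, put
\[
\BAD(T_G,E):=\Big\{x\in[0,1]:\liminf_{n\to\infty}\dist(T_G^nx,E)>0\Big\}.
\]
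The choice $E=\{0\}$ gives the badly approximable numbers. The choice $E=[0,\frac1{M+1}]$ gives the set $F_M^*$ of irrationals whose partial quotients are eventually at most $M$. We write $F_M$ for the Cantor set of those whose partial quotients are all at most $M$.

The badly approximable points of $C$ are null for the Cantor measure \cite{EFS}, but they have full dimension in $C$ \cite{KW,KTV}. Schmidt's game gives similar results for non-dense orbits \cite{BBFKW}. Recently Huang, Li, Wang and Yuan \cite{HLWY} showed that hyperplane absolute winning sets have full dimension in every irreducible self-conformal set. They applied this to twisted non-recurrent sets of piecewise expanding maps, and asked in general for the dimension of the intersection of a non-recurrent set with a fractal.

In all these results the avoided neighbourhood may be as small as one likes. Once it is prescribed, as for $F_M^*$, the set has dimension less than one and is no longer winning. One then expects codimensions to add.

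\begin{question}\label{q1}
Let $K\subseteq[0,1]$ be self-similar. Is the dimension of $\BAD(T_G,E)\cap K$ equal to $\max\{0,\dimH\BAD(T_G,E)+\dimH K-1\}$? In particular, does $C$ meet $F_2^*$?
\end{question}

The upper bound is an analogue of Furstenberg's intersection conjecture, proved for $\times p$ and $\times q$ by Shmerkin \cite{Shm} and Wu \cite{Wu}. For the lower bound one has to show that two given thin Cantor sets really meet. Since $K\cap(F+t)\ne\emptyset$ exactly when $t\in K-F$, this leads to a second classical problem.

\begin{question}\label{q2}
Let $K$ and $F$ be dynamically defined Cantor sets with $\dimH K+\dimH F>1$. When do $K+F$ and $K-F$ contain intervals?
\end{question}

Palis conjectured that this happens generically (see \cite{PT}), and Moreira and Yoccoz \cite{MY} proved it for an open and dense set of pairs. Their proof perturbs the sets, so it does not decide the question for a given pair. Newhouse's gap lemma \cite{New} applies to given pairs, but only to thick ones, and $(C,F_2)$ is not thick enough. When one of the sets is nonlinear, Moreira \cite{Mor} proved that the sum has dimension one. Algom, Rodriguez Hertz and Wang \cite{ARW} recently obtained absolute continuity for a class of the corresponding convolutions. This yields positive measure, which is weaker than containing an interval.

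We answer Question \ref{q2} for every pair formed by a self-similar set and a nonlinear $C^3$ set. We then answer Question \ref{q1} under the open set condition, and prove its lower bound for all self-similar sets.

\subsection{Sums and intersections with nonlinear Cantor sets}
By a \emph{$C^3$ IFS} we mean a finite family $\Psi=\{\psi_j\}$ of $C^3$ self-maps of a compact interval $I$ with $0<|\psi_j'|<1$. Its attractor $F$ is a \emph{self-conformal set}. Write $\kappa[g]:=g''/g'$. For a word $v=v_1\cdots v_n$ put $\psi_v:=\psi_{v_1}\circ\cdots\circ\psi_{v_n}$ and $\kappa_v:=\kappa[\psi_v]$. A left-infinite word $\omega=\cdots\omega_{-2}\omega_{-1}$ is called a \emph{past}. The limit $\kappa_\omega:=\lim_n\kappa_{\omega_{-n}\cdots\omega_{-1}}$ exists in $C^1(I)$; see Section \ref{s2}.

\begin{definition}
The system $\Psi$, and also its attractor $F$, is called
\begin{itemize}
\item[(i)] \emph{nonlinear} if $\kappa_\omega(y)\ne\kappa_{\tilde\omega}(y)$ for some $y\in F$ and some pasts $\omega,\tilde\omega$;
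\item[(ii)] \emph{uniformly nonlinear} if $\Psi$ has at least two maps, the intervals $\psi_j(I)$ are disjoint, and $\kappa_\omega(y)\ne\kappa_{\tilde\omega}(y)$ for all $y\in I$ whenever $\omega_{-1}\ne\tilde\omega_{-1}$.
\end{itemize}
\end{definition}

Condition (i) is the usual requirement that $F$ is not essentially affine \cite{MY,Mor}. Every $F_M$ with $M\ge2$ satisfies (ii); see Section \ref{s7}. Our first main result needs no separation condition on either set.

\begin{theorem}\label{tsum}
Let $K\subseteq\R$ be a self-similar set and let $F\subseteq\R$ be a nonlinear self-conformal set with $\sigma:=\dimH K+\dimH F-1>0$. Then each of $K+F$ and $K-F$ is the closure of its interior. Moreover, for every $\epsilon>0$ there is an open set $O\subseteq\R$, dense in $K-F$, such that
\[
\dimH K\cap(F+t)\ge\sigma-\epsilon\qquad\forall\ t\in O.
\]
\end{theorem}

It is deduced from the following more precise statement. For $R>1$, let $\cG_R$ be the set of $C^3$ maps $g:I\to\R$ with $R^{-1}\le|g'|\le R$ and $|g''|,|g'''|\le R$. Put $\cG_\infty:=\bigcup_R\cG_R$.

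\begin{theorem}\label{tcore}
Let $K\subseteq\R$ be a self-similar set with the open set condition and let $F\subseteq I$ be uniformly nonlinear. Put $a:=\dimH K$, $b:=\dimH F$ and $\sigma:=a+b-1$.
\begin{itemize}
\item[(i)] For every $g\in\cG_\infty$, the upper box dimension of $K\cap g(F)$ is at most $\max\{0,\sigma\}$.
\item[(ii)] Let $\sigma>0$. There is a function $\rho:\cG_\infty\to[0,\infty)$, H\"older continuous for the $C^1$ distance on each $\cG_R$, such that $t\mapsto\rho(g+t)$ is the density of the image of $\cH^a|_K\times\cH^b|_{g(F)}$ under $(x,z)\mapsto x-z$. If $\rho(g)>0$, then
\[
0<\cH^\sigma\big(K\cap g(F)\big)<\infty .
\]
\end{itemize}
\end{theorem}

\begin{remark}
(i) The threshold in Theorem \ref{tsum} is sharp, because $K+F$ is Lebesgue null when $\sigma<0$. Nonlinearity cannot be dropped. If $K=F$ is defined by the decimal digits $0,1,2,3$, then $\sigma>0$ but $\dimH(K+F)=\log7/\log10$. Our method gives no information when both sets are self-similar.

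(ii) Theorem \ref{tcore} (i) fails for general nonlinear $F$, since such a set may contain $K$.

(iii) By continuity of $\rho$, the intersections in Theorem \ref{tcore} (ii) persist, with the same dimension, under $C^3$-small changes of $g$.
\end{remark}

\subsection{Non-recurrent sets with a prescribed avoided region}
The next result answers Question \ref{q1}. We use the convention $\dimH\emptyset=0$.

\begin{theorem}\label{tgauss}
Let $E\subseteq[0,1]$ be a closed set containing $0$ and let $K\subseteq[0,1]$ be self-similar. Then
\[
\dimH\BAD(T_G,E)\cap K\ge\max\{0,\ \dimH\BAD(T_G,E)+\dimH K-1\},
\]
with equality if $K$ satisfies the open set condition.
\end{theorem}

For $E=\{0\}$ we recover the full dimension of the badly approximable numbers in $K$. Since $\dimH F_2=0.53128\ldots$ by \cite{JP}, Theorems \ref{tsum} and \ref{tgauss} cover every nontrivial bound on the partial quotients in Mahler's setting.

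\begin{corollary}
For every $M\ge2$, the set $C+F_M$ contains an interval and
\[
\dimH C\cap F_M^*=\frac{\log2}{\log3}+\dimH F_M-1 .
\]
In particular, $\dimH C\cap F_2^*=0.1622\ldots$.
\end{corollary}

We can also take the map to be linear and the fractal to be nonlinear. Fix an integer $q\ge2$ and $\delta>0$. For a continuous function $h:\R\to\R$, consider the twisted non-recurrent set
\[
\tN_\delta(h):=\Big\{x\in\R:\liminf_{n\to\infty}\dist\big(q^nx-h(x),\Z\big)>\delta\Big\}.
\]
Constant functions give fixed targets, and $h(x)=x$ gives non-recurrence. For a constant $z$, put $d_\delta(z):=\dimH\tN_\delta(z)$.

\begin{theorem}\label{ttwist}
For every nonlinear self-conformal set $F$,
\[
\dimH\tN_\delta(h)\cap F\ge\max\Big\{0,\ \sup_{y\in F}d_\delta(h(y))+\dimH F-1\Big\},
\]
with equality if $F$ is uniformly nonlinear.
\end{theorem}

\subsection{Method and organization}
As in \cite{MY}, we follow pairs of nearby cylinders of $K$ and $g(F)$ and rescale them to unit size. A rescaled pair has a relative slope and a relative translation. The danger is that, at a single scale, the translations of all surviving pairs concentrate where the two sets miss each other. Estimates valid at most scales are therefore not enough. We show that at \emph{every} large depth the slopes fill a set of almost full dimension (Proposition \ref{pslope}), and deduce the same for the translations (Proposition \ref{ptrans}). An $L^2$ estimate then gives exponential convergence to a density.

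Several ideas have antecedents. The passage from almost full dimension to equidistribution follows the scheme of \cite{BG,BHZ}. Our main tool, Lemma \ref{lshear}, is related to Hochman's inverse theorem \cite{Hoc}, to the commutator argument of Einsiedler and Katok \cite{EK}, and to the projection theorems of Orponen \cite{Orp} and Wu \cite{Wu2}. Its proof uses none of these. The entropy balance in Proposition \ref{pslope} resembles the analysis of adversarial walks on lossless expanders in \cite{DMOZ}. Lemma \ref{lcurv} adapts Hochman's argument against dimension drop.

Section \ref{s2} contains basic facts on the two systems and Section \ref{s3} the entropy lemmas. The two propositions are proved in Section \ref{s4}. Theorem \ref{tcore} is proved in Section \ref{s5}, Theorem \ref{tsum} in Section \ref{s6}, and Theorems \ref{tgauss} and \ref{ttwist} in Section \ref{s7}.

\section{Self-conformal sets and basic facts}\label{s2}

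From now on logarithms are in base $2$, and we often omit the sign $\circ$. The \emph{size} of a word $v$ of a $C^3$ IFS is $\|v\|:=\|\psi_v'\|_\infty$. Bounded distortion gives $|\psi_v'(y)|\asymp\|v\|$ and $\|vw\|\asymp\|v\|\|w\|$. The chain rule reads
\begin{equation}\label{chain}
\kappa[g\psi_w]=\kappa_w+\psi_w'\cdot(\kappa[g]\circ\psi_w).
\end{equation}
It shows that the $\kappa_v$ are bounded in $C^1(I)$ and that
\begin{equation}\label{forget}
\|\kappa[g\psi_w]-\kappa_w\|_{C^1}\lesssim\|w\|\cdot\|\kappa[g]\|_{C^1}.
\end{equation}
Hence $\kappa_\omega\in C^1(I)$ exists and depends continuously on $\omega$.

In the rest of this section and in Sections \ref{s4} and \ref{s5}, we work in the setting of Theorem \ref{tcore}, and we may assume $a>0$. Let $\{\phi_i\}$ generate $K$, and let $r_u$ be the derivative of $\phi_u$. We use the following standard consequences of the separation assumptions.
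\begin{itemize}
\item The measures $\cH^a|_K$ and $\cH^b|_F$ are Ahlfors regular, and the sets $\phi_iK$ overlap in $\cH^a$-null sets.
\item There are $O(2^{an})$ words with $|r_u|\asymp2^{-n}$ and $O(2^{bn})$ words with $\|v\|\asymp2^{-n}$. An interval of length $O(2^{-n})$ meets $O(1)$ of the corresponding sets $\phi_uK$ and $\psi_vI$.
\end{itemize}
Note also that these ratios $r_u$ take only $(n+2)^{O(1)}$ distinct values.

Fix a large $A$, and then $B$ large in terms of $A$. Let $\cG$ be the set of $g\in\cG_\infty$ with
\[
|\kappa[g]|\le A,\qquad|\kappa[g]'|\le A^2,\qquad B^{-1}\le\|g'\|_\infty\le B .
\]
This class is invariant under $g\mapsto g+t$, and every $\cG_R$ lies in a class of this kind. Implied constants may depend on the two systems and on $\cG$.

Let $g\in\cG$. A word $u$ has \emph{level $k$} if $|r_u|\le2^{-k}$ and no proper prefix of $u$ has this property. The same definition with $\|(g\psi_v)'\|_\infty\le2^{-k}$ gives the words $v$ of level $k$. For a pair $w=(u,v)$ of words of level $k$, put
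\[
g_w:=\phi_u^{-1}g\,\psi_v .
\]

\begin{lemma}\label{lren}
Let $g\in\cG$ and $k\ge0$.
\begin{itemize}
\item[(i)] If $w=(u,v)$ has level $k$, then $|r_u|\asymp\|v\|\asymp2^{-k}$ and $g_w\in\cG$.
\item[(ii)] Let $v,\tilde v$ have level $k$ and longest common suffix $z$. If $2^k\|z\|$ exceeds a suitable constant, then $|\kappa[g\psi_v]-\kappa[g\psi_{\tilde v}]|\gtrsim\|z\|$ everywhere on $I$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The first assertion is clear. With $\lambda:=\max_j\|\psi_j'\|_\infty<1$, formula \eqref{chain} gives $|\kappa[g\psi_j]|\le\lambda A+C_1$ and $|\kappa[g\psi_j]'|\le\lambda^2A^2+C_1A+C_1$, where $C_1$ depends only on $\Psi$. So the first two conditions defining $\cG$ are preserved. Next, $\|g_w'\|_\infty\le1/\min_i|r_i|$. If $v$ is empty, then $\|g_w'\|_\infty\ge\|g'\|_\infty$. Otherwise $\|g_w'\|_\infty\ge e^{-A|I|}\min_{j,y}|\psi_j'(y)|$ by minimality of $v$.

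(ii) By compactness, $|\kappa_\omega-\kappa_{\tilde\omega}|\gtrsim1$ on $I$ when $\omega_{-1}\ne\tilde\omega_{-1}$. By \eqref{forget}, the same holds for $\kappa[g\psi_e]-\kappa[g\psi_{\tilde e}]$ when $e,\tilde e$ are long words with different last letters. Write $v=ez$, $\tilde v=\tilde ez$ and use \eqref{chain}.
\end{proof}

Let $\cS_k(g)$ be the set of pairs $(u,v)$ of level $k$ with $\dist(\phi_uK,g\psi_vF)\le2^{-k}$, and put
\[
\M_*(n):=\sup_{g\in\cG}\#\cS_n(g).
\]
The prefix of level $k$ of a pair in $\cS_{k+n}(g)$ belongs to $\cS_k(g)$. Each word $v$ occurs in $O(1)$ pairs of $\cS_k(g)$.

\begin{lemma}\label{lcount}
For $g\in\cG$, there are $O(\M_*(n))$ pairs of words $(u,v)$ with
\begin{equation}\label{near}
|r_u|\asymp\|v\|\asymp2^{-n},\qquad\dist(\phi_uK,g\psi_vF)\lesssim2^{-n}.
\end{equation}
Each $w\in\cS_k(g)$ has $O(\M_*(n))$ extensions in $\cS_{k+n}(g)$. The limit $s_*:=\lim\frac1n\log\M_*(n)$ exists, and $\max\{0,\sigma\}\le s_*\le b$.
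\end{lemma}
\begin{proof}
Adding or removing boundedly many final letters turns a pair satisfying \eqref{near} into an element of $\cS_n(g+j2^{-n})$ for some integer $j=O(1)$. This proves the first assertion. The words appended to $w$ in an extension satisfy \eqref{near} for $g_w$, which proves the second. Thus $\M_*(k+n)\lesssim\M_*(k)\M_*(n)$, and the limit exists. Its bounds follow from $1\le\M_*(n)\lesssim2^{bn}$ and $\int\#\cS_n(g+t)\,dt\asymp2^{\sigma n}$.
\end{proof}

We finish with notation for slopes. Write $[x]_r:=\lfloor2^rx\rfloor$, coordinatewise for vectors, and fix $y_0\in F$. Let $V$ be a word of level $N$. Denote its prefix of level $k$ by $V_k$, and define $V_{k,k'}$ by $V_{k'}=V_kV_{k,k'}$. Put
\[
c_k:=k+\log|(g\psi_{V_k})'|,\qquad Q(k,r):=\big(V_{k-r,k},\,[c_k(y_0)]_r\big)\qquad(0\le r\le k\le N).
\]
The functions $c_k$ are bounded in $C^2(I)$. For $k\le k'$ and $Y:=\psi_{V_{k,k'}}(y_0)$ we have
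\begin{equation}\label{cocycle}
c_{k'}(y_0)=c_k(Y)+\log|\psi_{V_{k,k'}}'(y_0)|+k'-k .
\end{equation}
For functions $X,X'$ of a word or a pair of level $N$, we say that $X$ \emph{determines} $X'$ if each value of $X$ is compatible with at most $N^{O(1)}$ values of $X'$.

\begin{lemma}\label{lQ}
\begin{itemize}
\item[(i)] If two words have the same $V_{k-r,k}$, their functions $c_k'$ differ by $O(2^{-r})$ in $C^1$. If they have the same $Q(k,r)$, their functions $c_k$ differ by $O(2^{-r})$ in $C^2$.
\item[(ii)] For $k\le k'$, the pairs $(Q(k,r),V_{k,k'})$ and $(V_{k-r,k'},[c_{k'}(y_0)]_r)$ determine each other. In particular, $Q(k',r')$ determines $Q(k,r)$ if $k'-r'\le k-r$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $c_k'=\kappa[g\psi_{V_k}]/\ln2$, part (i) follows from \eqref{forget}. For (ii), a word can be cut in only $O(1)$ ways into two pieces whose sizes are prescribed up to constants. By (i), $V_{k-r,k}$ fixes $c_k(Y)-c_k(y_0)$ up to $O(2^{-r})$. Now use \eqref{cocycle}.
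\end{proof}

\section{Entropy lemmas}\label{s3}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. The symbol $\HH_D$ denotes entropy under the probability conditioned on an event $D$.

\begin{lemma}\label{lelem}
\begin{itemize}
\item[(i)] Let $Z,Z^*$ be independent with the same law on $\R$ or $\R^3$. If $[Z]_r$ takes at most $2^h$ values, then $\HH([Z]_r)\le h\,\PP(|Z-Z^*|>2^{-r})+O(1)$.
\item[(ii)] Let $X_1,\dots,X_p$ be functions on a set $\cV$ with $\#\cV\le2^{O(N)}$. There is $\cV'\subseteq\cV$ with $\#\cV'\ge N^{-O(p)}\#\cV$ such that, for the uniform measure on $\cV'$ and every $i$,
\[
\HH(X_i)\ge\log\#X_i(\cV')-O(p\log N).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is Fano's argument: condition on $Z^*$ and on whether $|Z-Z^*|>2^{-r}$. For (ii), sort the elements by the dyadic sizes of their fibres under all the $X_i$, and keep the largest class. If its $X_i$-fibres in $\cV$ have size in $[2^e,2^{e+1})$, then $\#X_i(\cV')\le2^{-e}\#\cV$ and $\HH(X_i)\ge\log\#\cV'-e-1$.
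\end{proof}

For laws $\mu,\mu'$ on $\R$, let $\dd_r(\mu,\mu')$ be the infimum of $\E\min\{1,2^r|Z-Z'|\}$ over all couplings. This metric is convex, translation invariant and bounded by the total variation distance. We write $\mu+\tau$ for a translate of $\mu$.

\begin{lemma}\label{lsat}
Let $Z$ be a bounded real random variable with law $\mu$, and let $L\ge2$. Suppose that $\dd_r(\mu,\mu+\tau)\le2^{-4L}$ for some $\tau$ with $2^{-r-2L}\le|\tau|\le L2^{-r}$. Then
\[
\HH([Z]_r\mid[Z]_{r-L})\ge L-O(\log L).
\]
\end{lemma}
\begin{proof}
Let $J$ be independent of $Z$ and uniform on the integers in $[0,2^{L-r}/|\tau|)$. Put $Z^*:=Z+J\tau$. Given $Z$, each value of $[Z^*]_r$ has probability $O(L2^{-L})$, while $[Z^*]_{r-L}$ takes at most two values. So the conclusion holds for $Z^*$.

Since $J\le2^{3L}$, the laws of $Z$ and $Z^*$ are at distance at most $2^{-L}$. Couple them so that $|Z-Z^*|\le2^{-r}$ outside an event of probability at most $2^{1-L}$. Conditioning on whether this event occurs shows that the two conditional entropies differ by $O(1+L2^{-L})$.
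\end{proof}

The next lemma is our main tool. Suppose two random graphs cross transversally above a random point $Y$, although each graph separately is almost independent of $Y$. Then the height of the crossing has almost full entropy.

\begin{lemma}\label{lshear}
Fix a function $\M$ with $\frac1n\log\M(n)\to s>0$. Let $m\to\infty$ along a sequence and let $\ell=o(m)$. For each $m$, let $P,\Gamma,Y,f,\tilde f$ be random variables with finitely many values, where $Y\in I$ and $f,\tilde f\in C^2(I)$ have norm $O(1)$. Let $D$ be an event with $\PP(D)\gtrsim1$. Assume that
\begin{itemize}
\item[(a)] $\HH([Y]_m\mid P,\Gamma)\ge sm-o(m)$, and each value of $(P,[Y]_r)$ is compatible with $O(\M(n))$ values of $[Y]_{r+n}$ whenever $0\le r\le r+n\le m$;
\item[(b)] $\II(f;Y\mid\Gamma)+\II(\tilde f;Y\mid\Gamma)=o(m)$;
\item[(c)] on $D$ we have $|f(Y)-\tilde f(Y)|\lesssim2^{-m}$ and $|f'(Y)-\tilde f'(Y)|\gtrsim2^{-\ell}$.
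\end{itemize}
Then $\HH_D(Y\mid\Gamma)\ge sm-o(m)$ and $\HH_D([f(Y)]_m\mid Y,\Gamma)\ge m-o(m)$.
\end{lemma}
\begin{proof}
We may increase $\ell$ so that $\ell\to\infty$. The variable
\[
\Lambda:=\big(1_D,\,[Y]_{2\ell},\,[f'(Y)]_{2\ell},\,[\tilde f'(Y)]_{2\ell}\big)
\]
has entropy $o(m)$, so (a) and (b) hold with $(\Gamma,\Lambda)$ in place of $\Gamma$. Given $P$, the variable $[Y]_m$ takes at most $2^{sm+o(m)}$ values. By Markov's inequality, (a) and (b) therefore hold for the law conditioned on a single value of $(\Gamma,\Lambda)$, outside a set of values of probability $o(1)$. As $\PP(D)\gtrsim1$, the first conclusion follows. For the second, we may now assume that $\Gamma$ and $\Lambda$ are constant and that $D$ holds.

Then $Y$ lies in a fixed interval on which $f'=p+O(2^{-2\ell})$ and $\tilde f'=\tilde p+O(2^{-2\ell})$, with constants satisfying $|\tilde p-p|\gtrsim2^{-\ell}$. On this interval the functions
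\[
G(y):=\frac{f(y)-py}{\tilde p-p},\qquad\tilde G(y):=\frac{\tilde f(y)-\tilde py}{\tilde p-p}
\]
are $o(1)$-Lipschitz. Put $Z:=G(Y)$. By (c), $Z-Y=\tilde G(Y)+O(2^{\ell-m})$.

Fix a large $L$, and let $m_1$ be the largest multiple of $L$ not exceeding $m-2\ell$. Choose $r$ uniformly in $\{L,2L,\dots,m_1\}$ and condition on $[Y]_r$. We call the resulting law a \emph{component}. The chain rule gives
\[
\sum_r\II(f;[Y]_{r+5L}\mid[Y]_r)\le5\,\II(f;Y)=o(m),
\]
and likewise for $\tilde f$. Hence, with probability $1-o(1)$, both $\II(f;[Y]_{r+5L})$ and $\II(\tilde f;[Y]_{r+5L})$ are $o(1)$ in the component.

Consider such a component. Up to errors $o(2^{-r})$, the variable $Z$ is a function of $f$, and $Z-Y$ is a function of $\tilde f$. Let $\mu$ and $\tilde\mu$ be the laws of $Z$ and $Z-Y$. Let $\mu_y$ be the law of $Z$ given $[Y]_{r+5L}=[y]_{r+5L}$. Pinsker's inequality gives
\[
\E\,\dd_r(\mu_Y,\mu)=o(1),\qquad\E\,\dd_r(\mu_Y-Y,\tilde\mu)\le2^{-5L}+o(1).
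\]
So for an independent copy $Y^*$ of $Y$ in the component,
\begin{equation}\label{inv}
\E\,\dd_r(\mu,\mu+Y-Y^*)\le2^{1-5L}+o(1).
\end{equation}

By (a), $\HH([Y]_{r+L}\mid P)\le(s+\epsilon_L)L$ in every component, where $0\le\epsilon_L\to0$ as $L\to\infty$. The mean of this entropy over the components is at least $sL-o(1)$. Thus $\HH([Y]_{r+L})\ge sL/2$ with probability at least $1-2\epsilon_L/s-o(1)$. In that case Lemma \ref{lelem} (i) gives $\PP(|Y-Y^*|>2^{-r-L})\ge s/4$. Together with \eqref{inv}, this provides a number $\tau$ as in Lemma \ref{lsat}. Therefore, given $\epsilon>0$, for large $L$ and then large $m$,
\begin{equation}\label{satsum}
\sum_r\HH([Z]_r\mid[Z]_{r-L},[Y]_r)\ge(1-\epsilon)m .
\end{equation}

It remains to condition on all of $Y$. Given $(f,[Y]_r)$, the variable $[Z]_r$ takes $O(1)$ values. Hence
\[
\sum_r\HH([Y]_r\mid[Y]_{r-L},[Z]_{r-L})\ge\HH([Y]_{m_1}\mid f)-O(m/L)\ge\HH([Y]_{m_1})-\epsilon m .
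\]
Adding \eqref{satsum} and using the chain rule, we get $\HH([Z]_{m_1}\mid[Y]_{m_1})\ge(1-2\epsilon)m$. For the same reason, $\II([Z]_{m_1};Y\mid[Y]_{m_1})\le\II(f;Y)+O(1)=o(m)$. Finally, $[Z]_{m_1}$ takes $O(1)$ values given $(Y,[f(Y)]_m)$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Distribution of slopes and translations}\label{s4}

In this section $N\to\infty$ along a sequence, and $g\in\cG$ may depend on $N$. Fix a function $\M$ with $\frac1n\log\M(n)\to s\in(0,1]$. A set $\cV$ of words of level $N$ is called \emph{extremal for $\M$} if $\#\cV\ge2^{sN-o(N)}$ and, on $\cV$, each value of $V_k$ is compatible with $O(\M(n))$ values of $V_{k+n}$.

For such a set, choose $\Delta$ with $\sqrt N\le\Delta=o(N)$ such that $\log\#\cV\ge sN-\Delta$ and $\log\M(n)\le sn+\Delta$ for all $n\le N$. Let $V$ be uniform on $\cV$. Splitting $V$ at levels $k\le k'$ and bounding the entropy of each of the three pieces from above, we get
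\begin{equation}\label{rate}
\HH(V_{k,k'}\mid V_k)=s(k'-k)+O(\Delta).
\end{equation}
Let $Y=\psi_{V_{k,k'}}(y_0)$ and $r\le k'-k$. Each of $[Y]_r$ and $V_{k,k+r}$ leaves $O(1)$ possibilities for the other. Consequently:
\begin{equation}\label{hypa}
\begin{gathered}
\text{hypothesis (a) of Lemma \ref{lshear} holds for $Y$ and $P=V_k$,}\\
\text{if $m\le k'-k$, $\Delta=o(m)$ and $\Gamma$ is a function of $P$.}
\end{gathered}
\end{equation}

\subsection{Slopes}

\begin{proposition}\label{pslope}
Let $\cV$ be extremal for $\M$ and let $n=\lfloor sN/20\rfloor$. Then $Q(N,n)$ takes at least $2^{(1+s)n-o(N)}$ values on $\cV$.
\end{proposition}
\begin{proof}
Put $J:=\lfloor(N/\Delta)^{1/4}\rfloor$, $\ell:=\lfloor n/J^2\rfloor$ and $m:=J\ell$. Then $J\to\infty$, $\Delta=o(\ell)$ and $J^2\log N=o(\Delta)$. By Lemma \ref{lQ} (ii) we may replace $n$ by $Jm$. We call $k$ a \emph{time} if $k\in N-\ell\Z$ and $N/2\le k\le N$. There are $O(J^2)$ times. By Lemma \ref{lelem} (ii), after passing to a subset we may assume that at every time
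\begin{equation}\label{flat}
S(k):=\HH(Q(k,n))\ge\log\#\{\text{values of }Q(k,n)\text{ on }\cV\}-O(\Delta).
\end{equation}

Let $h(k):=\HH(V_{k-n-\ell,k-n}\mid Q(k,n))$. This is the entropy forgotten in the step from $k-\ell$ to $k$. By Lemma \ref{lQ} (ii), the pair $(Q(k,n),V_{k-n-\ell,k-n})$ determines $(Q(k-\ell,n),V_{k-\ell,k})$. With \eqref{rate} this gives
\begin{equation}\label{balance}
S(k)\ge S(k-\ell)+s\ell-h(k)-O(\Delta).
\end{equation}

For a time $k$ and $0\le j\le J$, put $k_j:=k-n+jm$ and $Q_j:=Q(k_j,jm)$. For $j<J$ put
\[
X_j:=Q(k_j,(j+1)m),\qquad\iota(k,j):=\II(X_j;V_{k_j,k_j+m}\mid Q_j).
\]
For each fixed $k'$, the chain rule bounds the sum of $\iota(k,j)$ over the pairs with $k_j=k'$ by $\HH(V_{k',k'+m})+O(J\log N)=O(m)$. Hence $\sum_{k,j}\iota(k,j)=O(mN/\ell)$. Call $k$ \emph{good} if $\sum_j\iota(k,j)\le J^{1/3}m$. All but $o(N/\ell)$ times are good.

\begin{claim}\label{cl}
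If $k$ is good and $h(k)\ge s\ell/2$, then $S(k)\ge(1+s)n-o(N)$, uniformly in $k$.
\end{claim}

We first deduce the proposition. Let $\Theta\le2n$ denote the lower bound in the claim. By \eqref{balance}, $S(k)\ge S(k-\ell)+s\ell/3$ at each good time with $S(k)<\Theta$. Also $S(k)\ge S(k-\ell)-O(\ell)$ at every time. If $S(k)<\Theta$ held at all times, we would get $S(N)\ge sN/6-o(N)>\Theta$, a contradiction. So there is a last time with $S(k)\ge\Theta$. After it, $S$ can decrease only at times which are not good. Thus $S(N)\ge\Theta-o(N)$, as required.

\medskip\noindent\emph{$\bullet$ Proving Claim \ref{cl}.}
Put $i:=k-n$ and $\Gamma_j:=(Q_0,\dots,Q_j)$. Given $Q_j$, the variable $\Gamma_j$ takes at most $N^{O(J)}$ values. Let $\tilde V$ be a copy of $V$ which has the same value of $\Gamma_J$ and is conditionally independent of $V$ given this value. Tildes denote objects attached to $\tilde V$.

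Let $z$ be the shortest suffix of $V_i$ of size at most $2^{-\ell}$. It takes $O(2^\ell)$ values and determines $V_{i-\ell,i}$. So $\HH(z\mid\Gamma_J)\ge s\ell/2-o(\ell)$. By Fano's inequality, the event $D:=\{z\ne\tilde z\}$ has probability at least $s/3$. On $D$, the longest common suffix of $V_{k_j}$ and $\tilde V_{k_j}$ has size $\gtrsim2^{-\ell-jm}$. Lemma \ref{lren} (ii) gives
\begin{equation}\label{transv}
|c_{k_j}'-\tilde c_{k_j}'|\gtrsim2^{-\ell-jm}\quad\text{on }I .
\end{equation}

Fix $j<J$ with $\iota(k,j)\le J^{-1/3}m$. This excludes at most $J^{2/3}$ indices. For each value of $\Gamma_j$, choose a word with this value and call its $c_{k_j}$-function $c^0$. Define $c^1$ in the same way from $(\Gamma_j,X_j)$. Put
\[
f:=2^{jm}(c^1-c^0),\qquad Y:=\psi_{V_{k_j,k_{j+1}}}(y_0).
\]
By Lemma \ref{lQ} (i), $\|f\|_{C^2}=O(1)$, and $f$ differs from $2^{jm}(c_{k_j}-c^0)$ by $O(2^{-m})$ in $C^2$.

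We apply Lemma \ref{lshear} with $\Gamma=\Gamma_j$ and $P=V_{k_j}$. Hypothesis (a) is \eqref{hypa}. The point $Y$ is a function of $\Gamma_{j+1}$, so $\tilde Y=Y$ and $(\tilde f,Y,\Gamma_j)$ has the same law as $(f,Y,\Gamma_j)$. Hypothesis (b) follows from
\[
\II(f;Y\mid\Gamma_j)\le\iota(k,j)+O(J\log N)=o(m).
\]
By \eqref{cocycle}, $\Gamma_{j+1}$ fixes $f(Y)$ up to $O(2^{-m})$. This and \eqref{transv} give (c). We conclude that
\[
\HH_D(\Gamma_{j+1}\mid\Gamma_j)\ge\HH_D(Y,[f(Y)]_m\mid\Gamma_j)-O(1)\ge(1+s)m-o(m).
\]
The error is uniform, since the lemma can be applied to the worst pair $(k,j)$ for each $N$. Summing over $j$ gives $\HH_D(\Gamma_J)\ge(1+s)n-o(N)$. So $Q_J=Q(k,n)$ takes at least $2^{(1+s)n-o(N)}$ values, and the claim follows from \eqref{flat}.
\end{proof}

\subsection{Translations}

\begin{proposition}\label{ptrans}
Suppose that $s:=s_*>0$, and put $m:=\lfloor s^2N/400\rfloor$. Let $\cW\subseteq\cS_N(g)$ satisfy $\#\cW\ge2^{sN-o(N)}$. Then there is $g^*\in\cG$ such that the set
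\[
\big\{t\in\R:\ \|g_w-g^*-t\|_{C^1}\le C_22^{-m}\text{ for some }w\in\cW\big\}
\]
has Lebesgue measure at least $2^{-o(N)}$. Here $C_2$ is a constant.
\end{proposition}
\begin{proof}
Put $n_0:=\lfloor sN/20\rfloor$. Keep one pair for each second coordinate, and then apply Lemma \ref{lelem} (ii) to $Q(N,n_0)$. Let $W=(U,V)$ be uniform on the remaining set. By Lemma \ref{lcount}, the second coordinates form a set which is extremal for $\M_*$. Proposition \ref{pslope} gives
\begin{equation}\label{big}
\HH(Q(N,n_0))\ge(1+s)n_0-o(N).
\end{equation}
We use the notation $U_k,U_{k,k'},W_k,W_{k,k'}$ as for $V$, and write $g_k:=g_{W_k}$. Since $V_k$ leaves $O(1)$ possibilities for $W_k$, statements \eqref{rate} and \eqref{hypa} remain true when we condition on $W_k$ instead of $V_k$. Choose integers $d,\ell$ with $\Delta=o(d)$, $d=o(\ell)$ and $\ell=o(N)$.

For $m\le n\le n_0+2\ell$, write $k=N-n$ and define
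\[
\Gamma_n:=\big(Q(k,n),\,r_{U_k},\,\operatorname{sign}g_k',\,[g_k(y_0)]_n\big),\qquad\cF_n:=(\Gamma_n,W_{k,N}).
\]
As $|g_k'|=2^{c_k-k}/|r_{U_k}|$, the variable $\Gamma_n$ fixes $g_k$ up to $O(2^{-n})$ in $C^2$. By Lemma \ref{lcount}, it leaves $O(\M_*(n))$ possibilities for $W_{k,N}$. Comparison with \eqref{rate} yields
\begin{equation}\label{markov}
\II(W_k;W_{k,N}\mid\Gamma_n)=O(\Delta).
\end{equation}
With $Y:=\psi_{V_{k,N}}(y_0)$ we have
\begin{equation}\label{pos}
g_k(Y)=\phi_{U_{k,N}}(g_N(y_0)),\qquad g_N(y_0)=O(1).
\end{equation}
So $U_{k,N}$ fixes $g_k(Y)$ up to $O(2^{-n})$. Together with Lemma \ref{lQ} (ii), this shows that
\begin{equation}\label{Fn}
\cF_n\quad\text{and}\quad\big(U_{N-n,N},\,V_{N-2n,N},\,[c_N(y_0)]_n\big)\quad\text{determine each other.}
\end{equation}
In particular, $\cF_n$ determines $Q(N,n)$ and each $\cF_{n'}$ with $n'\le n$. Also $\HH(\cF_n)\le4n+O(\log N)$. Finally, put $\xi_n:=[c_N(y_0)]_{n+2\ell}$.

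\medskip\noindent\emph{$\bullet$ Step 1: uniformly for $m\le n\le n_0$, we have}
\begin{equation}\label{fresh}
\HH(\cF_{n+\ell}\mid\cF_n)\le\ell+2\HH(\xi_n\mid\cF_n)+o(\ell).
\end{equation}
Let $X:=Q(k,n+2\ell)$. By \eqref{Fn}, the triple $(\cF_n,X,U_{k-\ell,k})$ determines $\cF_{n+\ell}$. The word $U_{k-\ell,k}$ takes $O(2^\ell)$ values. So it suffices to prove that $\HH(X\mid\Gamma_n)\le2\HH(\xi_n\mid\cF_n)+o(\ell)$.

Let $W^*$ be a conditionally independent copy of $W$ given $W_k$, and mark its objects with stars. By \eqref{markov} and conditional independence, $\II(X;W_{k,N},W^*_{k,N}\mid\Gamma_n)=O(\Delta)$. Therefore
\[
\HH(X\mid\Gamma_n)\le2\HH(\xi_n\mid\cF_n)+\HH(X\mid\cF_n,\cF_n^*,\xi_n,\xi_n^*)+O(\Delta).
\]
By \eqref{cocycle}, the last conditioning fixes $c_k(Y)$ and $c_k(Y^*)$ up to $2^{-n-2\ell}$. Suppose that $|Y-Y^*|>2^{-d}$. For any two words $V_k$ compatible with these data, the functions $c_k'$ differ by $O(2^{d-n-2\ell})$ at some point. By Lemma \ref{lren} (ii), the two words share a suffix of size $O(2^{d-n-2\ell})$. This leaves $O(2^d)$ possibilities for $V_{k-n-2\ell,k}$, and hence for $X$.

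In any case $X$ has $2^{O(\ell)}$ possibilities given $\Gamma_n$. Given $W_k$, the variable $[Y]_d$ takes at most $2^{sd+O(\Delta)}$ values, and $\HH([Y]_d\mid W_k)\ge sd-O(\Delta)$. So Lemma \ref{lelem} (i) gives $\PP(|Y-Y^*|>2^{-d})=1-o(1)$. The last conditional entropy in the display is thus $o(\ell)$, which proves \eqref{fresh}.

\medskip\noindent\emph{$\bullet$ Step 2: choosing a scale.}
Sum \eqref{fresh} over $n\in\{m,m+\ell,\dots\}$ with $n\le n_0$. By \eqref{big} and $\HH(\cF_m)\le4m+o(N)$,
\[
2\sum_n\HH(\xi_n\mid\cF_n)\ge sn_0-4m-o(N).
\]
Let $\zeta:=[g_N(y_0)]_m$, so that $\HH(\zeta)\le m+O(1)$. Since $\cF_{n+2\ell}$ determines $(\cF_n,\xi_n)$,
\[
\sum_n\II(\xi_n;\zeta\mid\cF_n)\le\sum_n\big(\HH(\zeta\mid\cF_n)-\HH(\zeta\mid\cF_{n+2\ell})\big)+o(N)\le2m+o(N).
\]
Hence $\sum_n\HH(\xi_n\mid\cF_n,\zeta)\ge sn_0/2-4m-o(N)$. As $4m=sn_0/5+O(1)$, we can fix $n$ with
\begin{equation}\label{hidden}
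\HH(\xi_n\mid\cF_n,\zeta)\ge s\ell/4 .
\end{equation}

\medskip\noindent\emph{$\bullet$ Step 3: applying Lemma \ref{lshear}.}
Let $\tilde W$ be a conditionally independent copy of $W$ given $(\cF_n,\zeta)$. Given $\cF_n$, the variable $\xi_n$ takes $O(2^{2\ell})$ values. By \eqref{hidden} and Lemma \ref{lelem} (i), the event
\[
D:=\{|c_N(y_0)-\tilde c_N(y_0)|>2^{-n-2\ell}\}
\]
has probability at least $s/9$. For each value of $\Gamma_n$ choose a representative $g^0$ of $g_k$. Put $f:=2^n(g_k-g^0)$ and $\tilde f:=2^n(\tilde g_k-g^0)$.

We apply Lemma \ref{lshear} with $\Gamma=\Gamma_n$, $P=W_k$ and $2\ell$ in place of $\ell$. Hypothesis (a) is \eqref{hypa}. Hypothesis (b) follows from \eqref{markov}, since $(\tilde f,Y,\Gamma_n)$ and $(f,Y,\Gamma_n)$ have the same law. By \eqref{pos} and $\tilde\zeta=\zeta$, we have $|f(Y)-\tilde f(Y)|\lesssim2^{-m}$. By \eqref{cocycle}, we have $|f'(Y)-\tilde f'(Y)|\gtrsim2^{-2\ell}$ on $D$. Thus
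\[
\HH_D([f(Y)]_m\mid Y,\Gamma_n)\ge m-o(m).
\]
The pair $(Y,\Gamma_n)$ leaves $O(1)$ possibilities for $V_{k,N}$, and by \eqref{pos} also for $U_{k,N}$. So it determines $\cF_n$. Moreover, $(\cF_n,\zeta)$ determines $[f(Y)]_m$. Hence $\HH_D(\zeta\mid\cF_n)\ge m-o(m)$.

It follows that $\zeta$ takes at least $2^{m-o(m)}$ values on some fibre of $\cF_n$. On this fibre the derivatives $g_N'$ agree up to $O(2^{-n})$, and $n\ge m$. Take $g^*$ to be one of these maps $g_N$.
\end{proof}

\section{Proof of Theorem \ref{tcore}}\label{s5}

\subsection{Proof of part (i)}
It suffices to show that
\begin{equation}\label{sstar}
s_*=\max\{0,\sigma\}.
\end{equation}
Suppose that $s:=s_*>0$, and let $m$ be as in Proposition \ref{ptrans}. Choose $g\in\cG$ with $\#\cS_{N+m}(g)=\M_*(N+m)$. Let $\cW$ be the set of $w\in\cS_N(g)$ having at least $\M_*(N+m)/(2\M_*(N))=2^{sm-o(N)}$ extensions in $\cS_{N+m}(g)$. These pairs account for at least half of $\cS_{N+m}(g)$, so $\#\cW\ge2^{sN-o(N)}$ by Lemma \ref{lcount}.

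Apply Proposition \ref{ptrans}. For a set of $t$ of measure at least $2^{-o(N)}$, there are at least $2^{sm-o(N)}$ pairs satisfying \eqref{near} at scale $2^{-m}$ for the map $g^*+t$. There are only $O(2^{(a+b)m})$ pairs of words of this size, and each is counted for a set of $t$ of measure $O(2^{-m})$. Hence $sm-o(N)\le\sigma m$, so $s\le\sigma$. With Lemma \ref{lcount} this proves \eqref{sstar}.

\subsection{Proof of part (ii)}
Now $s_*=\sigma\in(0,1]$. Put $\mu:=\cH^a|_K$ and $\nu_g:=\cH^b|_{g(F)}=g_*(|g'|^b\,\cH^b|_F)$. Let $\lambda_g$ be the image of $\mu\times\nu_g$ under $(x,z)\mapsto x-z$. Fix a smooth even probability density $\chi$ supported in $[-1,1]$, and put $\chi_\delta(x):=\delta^{-1}\chi(x/\delta)$. Define
\[
\rho_\delta(g):=\int\chi_\delta\,d\lambda_g,\qquad\cD_\delta:=\rho_{\delta/2}-\rho_\delta,\qquad e_\delta(g):=\int|\cD_\delta(g+t)|\,dt .
\]
Then $\rho_\delta(g+t)=\chi_\delta*\lambda_g(t)$, so $e_\delta(g)=O(1)$. For $\delta\le1$ and maps with derivatives of size $\asymp1$,
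\begin{equation}\label{lip}
|\rho_\delta(g)-\rho_\delta(\hat g)|\lesssim\delta^{-2}\|g-\hat g\|_{C^1}.
\end{equation}
The same bound holds for $e_\delta$, because $t\mapsto\cD_\delta(g+t)$ is supported in an interval of length $O(1)$. Scaling of Hausdorff measures gives
\begin{equation}\label{renorm}
\rho_\delta(g)=\sum_{w=(u,v)\text{ of level }N}|r_u|^\sigma\,\rho_{\delta/|r_u|}(g_w).
\end{equation}
If $\delta\le2^{-N}$, only pairs in $\cS_N(g)$ contribute. Taking $2^{-N}\asymp\delta$ and using \eqref{sstar}, we get $\rho_\delta\le\delta^{-o(1)}$ uniformly on $\cG$.

\medskip\noindent\emph{$\bullet$ Step 1: an average over slopes.}
This is the classical estimate behind Marstrand's theorem. Ahlfors regularity gives $\int_{|\xi|\le X}|\hat\mu|^2\lesssim X^{1-a}$ and $\int_{|\xi|\le X}|\hat\nu_g|^2\lesssim X^{1-b}$ for $X\ge1$; see \cite{Mat}. So $\int_{p\asymp1}|\hat\nu_g(p\xi)|^2dp\lesssim(1+|\xi|)^{-b}$. By Plancherel's theorem and a dyadic decomposition,
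\[
\int_{p\asymp1}\int|\cD_\delta(pg+t)|^2\,dt\,dp\lesssim\sum_{j\ge0}2^{-\sigma j}\min\{1,2^j\delta\}^2\lesssim\delta^\sigma .
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{avg}
\int_{p\asymp1}e_\delta(pg)^2\,dp\lesssim\delta^\sigma\qquad\forall\ g\in\cG .
\end{equation}

\medskip\noindent\emph{$\bullet$ Step 2: there is $\gamma\in(0,1)$ with $e_\delta(g)\lesssim\delta^\gamma$ on $\cG$.}
Given a small $\delta$, choose $N$ such that $\delta\asymp2^{-N-h}$, where $n:=\lfloor bN/20\rfloor$ and $h:=n/3$. By \eqref{renorm},
\begin{equation}\label{l1}
e_\delta(g)\le\sum_{w=(u,v)\text{ of level }N}|r_u|^{a+b}\,e_{\delta/|r_u|}(g_w).
\end{equation}
For fixed $u$, call $v$ \emph{bad} if $e_{\delta/|r_u|}(g_{(u,v)})>2^{-\sigma h/4}$. We claim that there is $\eta>0$ such that, for all small $\delta$ and all $g$ and $u$, at most $2^{(b-\eta)N}$ words are bad.

Otherwise, along some sequence the bad words form a set which is extremal for $\M(j)=2^{bj}$. The word $V_{N-n,N}$ takes $O(2^{bn})$ values. By Proposition \ref{pslope}, there is a family of bad words, with the same $V_{N-n,N}$ and the same orientation, on which $[c_N(y_0)]_n$ takes at least $2^{n-o(N)}$ values. Let $g^*$ be one of the corresponding maps $g_{(u,v)}$. By Lemma \ref{lQ} (i), each of these maps is, up to a translation, within $O(2^{-n})$ in $C^1$ of $pg^*$, where $p\asymp1$ is a fixed multiple of $2^{c_N(y_0)}$. The resulting error in \eqref{lip} is $O(2^{2h-n})=O(2^{-h})$. So $e_{\delta/|r_u|}(pg^*)\gtrsim2^{-\sigma h/4}$ for a set of $p$ of measure at least $2^{-o(N)}$. This contradicts \eqref{avg} and proves the claim.

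Now \eqref{l1} gives $e_\delta(g)\lesssim2^{-\eta N}+2^{-\sigma h/4}$, as required.

\medskip\noindent\emph{$\bullet$ Step 3: there is $\alpha>0$ with $|\cD_\delta(g)|\lesssim\delta^\alpha$ on $\cG$.}
This time choose $N$ such that $\delta\asymp2^{-N-h}$, where $m:=\lfloor\sigma^2N/400\rfloor$ and $h:=m/3$. Call $w=(u,v)\in\cS_N(g)$ \emph{bad} if $|\cD_{\delta/|r_u|}(g_w)|>2^{-\gamma h/2}$.

Suppose that along some sequence at least $2^{\sigma N-o(N)}$ pairs are bad. We may assume that they all have the same $r_u$. Proposition \ref{ptrans} and \eqref{lip} then give $g^*\in\cG$ with $e_{\delta/|r_u|}(g^*)\ge2^{-\gamma h/2-o(N)}$. This contradicts Step 2. So there is $\eta'>0$ such that, for small $\delta$, at most $2^{(\sigma-\eta')N}$ pairs are bad. By \eqref{renorm}, \eqref{sstar} and the bound $\rho_\delta\le\delta^{-o(1)}$,
\[
|\cD_\delta(g)|\le2^{o(N)}\big(2^{-\eta'N}+2^{-\gamma h/2}\big),
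\]
as required.

\medskip\noindent\emph{$\bullet$ Step 4: conclusion.}
By Step 3, $\rho_{2^{-n}}$ converges on $\cG$ to a bounded function $\rho$, with error $O(2^{-\alpha n})$. The limit does not depend on the choice of $\cG$. By \eqref{lip}, it is H\"older continuous for the $C^1$ distance. The function $t\mapsto\rho(g+t)$ is the density of $\lambda_g$. In particular, all the $\rho_\delta$ are uniformly bounded on $\cG$.

Each pair in $\cS_n(g)$ contributes $\asymp2^{-(a+b)n}$ to the $\lambda_g$-measure of an interval of length $O(2^{-n})$ around $0$. Hence $\#\cS_n(g)\lesssim2^{\sigma n}$, and $\cH^\sigma(K\cap g(F))<\infty$.

Finally, consider the measures $(\chi_\delta*\nu_g)\,\mu$, of total mass $\rho_\delta(g)$. Let $\delta\le2^{-n}$. Only $O(1)$ pairs of level $n$ contribute to the mass of a given interval of length $2^{-n}$. As in \eqref{renorm}, each contributes $O(2^{-\sigma n})$. So a weak limit as $\delta\to0$ is supported on $K\cap g(F)$, has mass $\rho(g)$, and gives mass $O(r^\sigma)$ to intervals of length $r$. The mass distribution principle yields $\cH^\sigma(K\cap g(F))\gtrsim\rho(g)$. This completes the proof. \qed

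\section{Proof of Theorem \ref{tsum}}\label{s6}

The theorem follows from Theorem \ref{tcore} and the next result. A \emph{subsystem} is an IFS consisting of finitely many maps $\psi_v$, possibly restricted to a subinterval.

\begin{proposition}\label{psub}
A nonlinear $C^3$ IFS with $\dimH F>0$ has uniformly nonlinear subsystems whose attractors have dimension arbitrarily close to $\dimH F$.
\end{proposition}

We first separate the cylinders, using Falconer's construction \cite{Fal} as in \cite{HLWY}. Among the words of size $\asymp2^{-n}$, take a maximal family with disjoint intervals $\psi_vI$. Their $O(2^{-n})$-neighbourhoods cover $F$, so the family has at least $2^{(\dimH F-o(1))n}$ members. By nonlinearity and continuity, there are words $p,e,\tilde e$ such that $\kappa_{\omega e}\ne\kappa_{\tilde\omega\tilde e}$ everywhere on $\psi_pI$ for all pasts $\omega,\tilde\omega$. Replace one word $v$ of the family by $pv\tilde e$ and every other word by $pve$. The resulting subsystem is nonlinear, has disjoint intervals, and has dimension $\dimH F-o(1)$.

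In proving Proposition \ref{psub} we may therefore assume that the intervals $\psi_jI$ are disjoint.

\begin{lemma}\label{lspan}
For every $y\in F$, the vectors $(1,\kappa_\omega(y),\kappa_\omega'(y))$ span $\R^3$ as $\omega$ varies.
\end{lemma}
\begin{proof}
Let $\Sigma(y):=\{(\kappa_\omega(y),\kappa_\omega'(y))\}\subseteq\R^2$. By \eqref{chain}, $\Sigma(y)$ contains the image of $\Sigma(\psi_vy)$ under an invertible affine map with linear part
\[
(x_1,x_2)\mapsto\big(\psi_v'(y)x_1,\ \psi_v''(y)x_1+\psi_v'(y)^2x_2\big).
\]
The points $\psi_vy$ are dense in $F$. So if the first coordinate is constant on one set $\Sigma(y)$, it is constant on each of them, contrary to nonlinearity. By compactness, its oscillation on $\Sigma(y)$ is bounded below.

Likewise, if one set $\Sigma(y)$ lies in a line, then each of them does. The slopes $\alpha(y)$ of these lines are then bounded, and $\alpha(y)=\kappa_v(y)+\psi_v'(y)\alpha(\psi_vy)$. Letting $v$ run through the suffixes of a past $\omega$, we get $\kappa_\omega(y)=\alpha(y)$. This again contradicts nonlinearity.
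\end{proof}

\begin{lemma}\label{lcurv}
Let $0<t<\dimH F$. Then $[\kappa_\omega(y)]_n$ takes at least $2^{tn-o(n)}$ values as $\omega$ varies, uniformly in $y\in F$.
\end{lemma}
\begin{proof}
After passing to an iterate, $\sum_j\min|\psi_j'|^t\ge1$. Choose positive probabilities $p_j\le\min|\psi_j'|^t$, and let $\theta$ be a random past with independent letters of this law. Put $h_n(y):=\HH([\kappa_\theta(y)]_n)$ and $h_n:=\inf_{y\in F}h_n(y)$.

Write $\theta=\omega v$, where $v$ is the shortest suffix of size at most $2^{-n}$. Then $\omega$ is independent of $v$ and has the law of $\theta$. Moreover $\HH(v)\ge tn$, and
\begin{equation}\label{dual}
\kappa_\theta(y)=\kappa_v(y)+\psi_v'(y)\,\kappa_\omega(\psi_vy).
\end{equation}
Conditioning on $v$ gives $h_{n+L}(y)-h_n(y)\ge h_L-O(1)$. So $d:=\lim h_n/n$ exists, and it suffices to prove $d\ge t$. Suppose that $d<t$. In particular $d<1$.

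For each $n$ choose $y\in F$ with $h_{2n}(y)=2dn+o(n)$. Then $h_n(y)=dn+o(n)$. Put
\[
\Gamma:=[\kappa_v(y)]_n,\qquad Y:=\big(2^n\kappa_v(y)-\Gamma,\ 2^n\psi_v'(y),\ \psi_vy\big),\qquad Z:=Y_1+Y_2\kappa_\omega(Y_3).
\]
Thus $Y$ is bounded, $|Y_2|\asymp1$ and $Z=2^n\kappa_\theta(y)-\Gamma$. The integers $\Gamma$ and $[\kappa_\theta(y)]_n$ differ by $O(1)$, and $[Y_3]_n$ leaves $O(1)$ possibilities for $v$. Hence
\begin{equation}\label{dd}
\HH([Z]_n\mid\Gamma)=dn+o(n),\qquad\HH([Y]_n\mid\Gamma)\ge(t-d)n-o(n).
\end{equation}

Fix a large $L$ and then a large $k$. Let $\Omega$ be the word formed by the last $k$ letters of $\omega$. By \eqref{chain}, $\HH([Z]_n\mid v,\Omega)\ge dn-o(n)$. So \eqref{dd} gives
\begin{equation}\label{small}
\II([Z]_n;Y\mid\Gamma,\Omega)=o(n).
\end{equation}
Choose $r$ uniformly in $L\Z\cap[\sqrt n,n-\sqrt n]$. Let $\mu$ be the law of $Z$ given $(\Gamma,[Y]_r,\Omega)$, and let $H_\mu$ be the value of $\HH([Z]_r\mid[Z]_{r-L})$ under $\mu$. Condition further on $v$ and on the shortest suffix of $\omega$ of size at most $2^{L-r}$. This shows that always
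\begin{equation}\label{always}
H_\mu\ge h_L-O(1).
\end{equation}

Let $Y^*$ be a conditionally independent copy of $Y$ given $(\Gamma,[Y]_r)$, with $(Y,Y^*)$ independent of $\omega$. Put
\[
\tau:=\big\langle Y^*-Y,\ (1,\kappa_\omega(Y_3),Y_2\kappa_\omega'(Y_3))\big\rangle .
\]
By \eqref{dd} and Lemma \ref{lelem} (i), we have $|Y-Y^*|>2^{-r-L}$ with probability at least $(t-d)/4$. By Lemma \ref{lspan} and compactness, given $Y$ and $Y^*$ we have $|\tau|\gtrsim|Y-Y^*|$ with probability $\gtrsim1$. So there is $c>0$, independent of $L$, $k$ and $n$, such that
\begin{equation}\label{tau}
\PP\big(2^{-r-2L}\le|\tau|\le L2^{-r}\big)\ge c .
\end{equation}

Let $\mu_x$ be the law of $x_1+x_2\kappa_{\hat\omega}(x_3)$, where $\hat\omega$ is a random past conditioned to end in $\Omega$. Then $\mu_Y$ is within $O(2^{-5L})$, for $\dd_r$, of the law of $Z$ given $(\Gamma,[Y]_{r+5L},\Omega)$. By \eqref{small}, the chain rule and Pinsker's inequality, with probability $1-o(1)$ both $\mu_Y$ and $\mu_{Y^*}$ are within $O(2^{-5L})+o(1)$ of $\mu$.

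On the other hand, the functions $\kappa_{\hat\omega}'$ are equicontinuous, and $\|\kappa_{\hat\omega}-\kappa_\omega\|_{C^1}\le2^{-5L}$ if $k$ is large. Taylor's formula gives $\dd_r(\mu_{Y^*},\mu_Y+\tau)\le O(2^{-5L})+o(1)$. Hence $\dd_r(\mu,\mu+\tau)\le2^{-4L}$ with probability $1-o(1)$.

By \eqref{tau} and Lemma \ref{lsat}, $H_\mu\ge L-O(\log L)$ with probability at least $c-o(1)$. Summing over $r$ and using \eqref{always}, we obtain
\[
\frac1n\HH([Z]_n\mid\Gamma)\ge c+(1-c)\frac{h_L}L-O\Big(\frac{\log L}L\Big)-o(1).
\]
Let $n\to\infty$ and then $L\to\infty$. By \eqref{dd} we get $d\ge c+(1-c)d$, which contradicts $d<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psub}]
Let $0<t<\dimH F$, and let $A_0$ bound all the $|\kappa_\omega|$. Apply Lemma \ref{lcurv} with a slightly larger exponent. In view of \eqref{dual}, for large $L$ and each $y\in F$ there is a set $\cB(y)$ of at least $2^{tL}$ words $v$ such that $2^{-L}\lesssim\|v\|\le2^{-L}$ and the numbers $\kappa_v(y)$ are $(2A_0+1)2^{-L}$-separated.

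Fix $y_0\in F$ and consider all words $v=v_k\cdots v_1$ with $v_j\in\cB(\psi_{v_{j-1}\cdots v_1}y_0)$. Suppose that two such choices $v,\tilde v$ first differ at the index $j$, and put $z:=v_{j-1}\cdots v_1$. For any pasts $\omega,\tilde\omega$, formula \eqref{chain} gives
\[
\kappa_{\omega v}-\kappa_{\tilde\omega\tilde v}=\psi_z'\cdot(G\circ\psi_z),
\]
where $G$ is $O(1)$-Lipschitz and $|G(\psi_zy_0)|\ge2^{-L}$. So this difference has no zero on $\psi_pI$, where $p$ is a long word, independent of $k$, with $y_0\in\psi_pI$. In particular, different choices give different words.

Keep the words with the most frequent number of letters. There are $\gtrsim2^{tLk}/(Lk)$ of them, and their intervals are disjoint. The maps $\psi_{pv}$ form a uniformly nonlinear IFS on $\psi_pI$. Their derivatives are $\gtrsim\|p\|2^{-(L+O(1))k}$. Letting $k\to\infty$ and then $L\to\infty$, we obtain attractors of dimension at least $t-o(1)$.
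\end{proof}

\begin{proof}[Proof of Theorem \ref{tsum}]
Let $0<\epsilon<\sigma$. Falconer's construction and Proposition \ref{psub} give a strongly separated self-similar set $K_0\subseteq K$ and a uniformly nonlinear set $F_0\subseteq F$ with $\dimH K_0+\dimH F_0-1\ge\sigma-\epsilon$. Let $\rho$ be the function of Theorem \ref{tcore} for $(K_0,F_0)$.

For any words $u,v$ of the original systems, the set
\[
O_{u,v}:=\big\{t:\rho\big(\phi_u^{-1}\circ(\psi_v+t)\big)>0\big\}
\]
is open and non-empty. It is contained in $\phi_uK-\psi_vF$, and $\dimH K\cap(F+t)\ge\sigma-\epsilon$ for each of its points $t$. The union $O$ of these sets is therefore dense in $K-F$. For $K+F$, apply the result to $-K$.
\end{proof}

\section{Proofs of Theorems \ref{tgauss} and \ref{ttwist}}\label{s7}

We use either continued fraction expansions with a finite set of digits or expansions in base $q$. A subshift is identified with the corresponding compact set of numbers. For a set $\cB$ of digit words of equal length, let $F(\cB)$ be the set of numbers whose expansions are concatenations of words in $\cB$. We recall two standard approximations.

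\begin{lemma}\label{lblock}
Let $X$ be a non-empty subshift and let $\epsilon>0$.
\begin{itemize}
\item[(i)] There is $\cB$ with $X\subseteq F(\cB)$ and $\dimH F(\cB)\le\dimH X+\epsilon$.
\item[(ii)] For each $k$ there is $\cB$ with $\dimH F(\cB)\ge\dimH X-\epsilon$ such that every block of $k$ digits occurring in $F(\cB)$ occurs in $X$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Put $t:=\dimH X+\epsilon$. Cover $X$ by finitely many cylinders with $\sum\|v\|^t<1$. By invariance, each word of $X$ is a concatenation of these words followed by a bounded remainder. So the sum of $\|v\|^t$ over the words of $X$ of length $p$ tends to $0$. Let $\cB$ be the set of these words for a large $p$.

(ii) The blocks of $X$ of length $k$ define a subshift of finite type containing $X$. One of its irreducible components has dimension at least $\dimH X$. For $t$ below this dimension, the sum of $\|v\|^t$ over the words of length $p$ of the component tends to infinity. Each such word can be extended by boundedly many letters to a loop at a fixed vertex of the defining graph. Hence the loops of a suitable common length form a set $\cB$ with $\dimH F(\cB)\ge t$.
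\end{proof}

\subsection{Proof of Theorem \ref{tgauss}}
Let $\psi_j(y):=1/(j+y)$. For $M\ge2$, the maps $\psi_1,\dots,\psi_M$ form a $C^3$ IFS with disjoint intervals on the convex hull $I\subseteq(0,1)$ of $F_M$. We have $|\psi_v'(y)|=(q_n+q_{n-1}y)^{-2}$, where $q_n$ is the denominator of $[0;v_1,\dots,v_n]$. It follows that
\[
\kappa_\omega(y)=-\frac{2\beta}{1+\beta y},\qquad\beta=[0;\omega_{-1},\omega_{-2},\dots].
\]
Distinct pasts give distinct numbers $\beta$. So every set $F(\cB)$ with $\#\cB\ge2$ is uniformly nonlinear.

For $\delta>0$, let $X_\delta$ be the set of $x$ with $\dist(T_G^nx,E)\ge\delta$ for all $n\ge0$. Since $0\in E$, this is a subshift on finitely many digits. Moreover,
\begin{equation}\label{union}
\BAD(T_G,E)=\bigcup_{j\ge1}\bigcup_v\psi_v(X_{1/j}),
\end{equation}
where $v$ runs over all finite words of positive integers. In particular, $\dimH\BAD(T_G,E)=\sup_\delta\dimH X_\delta$. Under the open set condition, the upper bound follows from \eqref{union}, Lemma \ref{lblock} (i) and Theorem \ref{tcore} (i).

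For the lower bound, we may assume that $\sigma:=\dimH\BAD(T_G,E)+\dimH K-1>0$. Let $0<\epsilon<\sigma$. Falconer's construction gives a strongly separated subsystem $\{\phi_i\}$ with attractor $K_0\subseteq K$. Appending a letter where necessary, we make all its maps increasing. Lemma \ref{lblock} (ii), applied to $X_\delta$ with $k$ large, gives a set $F=F(\cB)\subseteq X_{\delta/2}$. We choose these so that $\dimH K_0+\dimH F-1\ge\sigma-\epsilon$.

Let $\rho$ be the function of Theorem \ref{tcore} for $(K_0,F)$. Let $O$ be the set of $g\in\SL_2(\R)$ which, as M\"obius maps, have no pole in $I$ and satisfy $\rho(g)>0$. This set is open. It is non-empty, since it contains a translation.

We use the following case of a theorem of Simmons and Weiss \cite[Theorem 1.1]{SW}. Let $h_i=\left(\begin{smallmatrix}c_i&y_i\\0&1/c_i\end{smallmatrix}\right)$ be finitely many matrices with $c_i>1$, $y_1=0$ and some $y_i\ne0$. Then for every $x\in\SL_2(\R)/\SL_2(\Z)$ and almost every sequence of independent uniform indices, the points $h_{i_n}\cdots h_{i_1}x$ equidistribute for the invariant probability measure.

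The matrices of the maps $\phi_i^{-1}$ have this form after conjugation by the translation taking the fixed point of $\phi_1$ to $0$. So there are a word $u$ and $\gamma\in\SL_2(\Z)$ with $\phi_u^{-1}\gamma\in O$. By Theorem \ref{tcore} (ii),
\[
\dimH K\cap\gamma(F)\ge\dimH K_0\cap\phi_u^{-1}\gamma(F)\ge\sigma-\epsilon .
\]
By Serret's theorem, the continued fractions of $\gamma(y)$ and $y$ have a common tail. Thus $K\cap\gamma(F)\subseteq\BAD(T_G,E)$. Letting $\epsilon\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{ttwist}}
First let $h\equiv z$ be constant. Let $X_{\delta'}$ be the set of $x\in[0,1]$ with $\dist(q^nx-z,\Z)\ge\delta'$ for all $n\ge0$. Then $\tN_\delta(z)$ is a countable union of affine copies of sets $X_{\delta'}$ with $\delta'>\delta$, and it is invariant under translation by $\Z[1/q]$. In base $q$ the sets $F(\cB)$ are self-similar with the open set condition. For uniformly nonlinear $F$, the upper bound therefore follows from Lemma \ref{lblock} (i) and Theorem \ref{tcore} (i).

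For the lower bound, assume that $d_\delta(z)+\dimH F>1$. Lemma \ref{lblock} (ii) gives self-similar sets $K\subseteq\tN_\delta(z)$ of dimension arbitrarily close to $d_\delta(z)$. For every word $v$, the proof of Theorem \ref{tsum} gives a non-empty open set of $t$ with $\dimH K\cap(\psi_vF+t)\ge\dimH K+\dimH F-1-\epsilon$. Taking $t\in\Z[1/q]$, we obtain
\begin{equation}\label{local}
\dimH\tN_\delta(z)\cap\psi_vF\ge d_\delta(z)+\dimH F-1\qquad\text{for every word }v.
\end{equation}

Now let $h$ be continuous. The set $\tN_\delta(h)\cap F$ is covered by the sets $\tN_\delta(h(y))$, with $y$ in a countable dense subset of $F$. This gives the upper bound. Conversely, let $y\in F$ and $\delta'>\delta$. For a small cylinder $\psi_vF$ containing $y$, we have $\tN_{\delta'}(h(y))\cap\psi_vF\subseteq\tN_\delta(h)$. The lower bound follows from \eqref{local} and the identity $d_\delta(z)=\sup_{\delta'>\delta}d_{\delta'}(z)$. \qed

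\begin{thebibliography}{99}
\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang. Absolutely continuous convolutions and projections of fractal measures. arXiv:2609.36035.
\bibitem{BHZ} T. B\'enard, W. He and H. Zhang. Khintchine dichotomy for self-similar measures. arXiv:2409.08061.
\bibitem{BG} J. Bourgain and A. Gamburd. On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$. \emph{Invent. Math.}, 171, 2008.
\bibitem{BBFKW} R. Broderick, Y. Bugeaud, L. Fishman, D. Kleinbock and B. Weiss. Schmidt's game, fractals, and numbers normal to no base. \emph{Math. Res. Lett.}, 17, 2010.
\bibitem{DMOZ} D. Doron, D. Moshkovitz, J. Oh and D. Zuckerman. Almost Chor--Goldreich sources and adversarial random walks. In \emph{Proc. STOC}, 2023.
\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira. Diophantine approximations on fractals. \emph{Geom. Funct. Anal.}, 21, 2011.
\bibitem{EK} M. Einsiedler and A. Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.}, 56, 2003.
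\bibitem{Fal} K. J. Falconer. Dimensions and measures of quasi self-similar sets. \emph{Proc. Amer. Math. Soc.}, 106, 1989.
\bibitem{Hoc} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.}, 180, 2014.
\bibitem{HLWY} J. Huang, B. Li, B. Wang and N. Yuan. A winning approach to the intersections of twisted non-recurrent sets with fractals. arXiv preprint, December 2025.
\bibitem{JP} O. Jenkinson and M. Pollicott. Computing the dimension of dynamically defined sets: $E_2$ and bounded continued fractions. \emph{Ergodic Theory Dynam. Systems}, 21, 2001.
\bibitem{KW} D. Kleinbock and B. Weiss. Badly approximable vectors on fractals. \emph{Israel J. Math.}, 149, 2005.
\bibitem{KTV} S. Kristensen, R. Thorn and S. Velani. Diophantine approximation and badly approximable sets. \emph{Adv. Math.}, 203, 2006.
\bibitem{Mah} K. Mahler. Some suggestions for further research. \emph{Bull. Austral. Math. Soc.}, 29, 1984.
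\bibitem{Mat} P. Mattila. \emph{Fourier Analysis and Hausdorff Dimension}. Cambridge University Press, 2015.
\bibitem{Mor} C. G. Moreira. Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps. arXiv:1611.00933.
\bibitem{MY} C. G. Moreira and J.-C. Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.}, 154, 2001.
\bibitem{New} S. Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES}, 50, 1979.
\bibitem{Orp} T. Orponen. On the projections of Ahlfors regular sets in the plane. arXiv:2410.06872.
\bibitem{PT} J. Palis and F. Takens. \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}. Cambridge University Press, 1993.
\bibitem{Shm} P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math.}, 189, 2019.
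\bibitem{SW} D. Simmons and B. Weiss. Random walks on homogeneous spaces and Diophantine approximation on fractals. \emph{Invent. Math.}, 216, 2019.
\bibitem{Wu} M. Wu. A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets. \emph{Ann. of Math.}, 189, 2019.
\bibitem{Wu2} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. arXiv:2503.21923.
\end{thebibliography}
\end{document}
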